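\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\del{\partial}
\def\mixed{\partial_1\overline{\partial}_2}
\def\Fal{{\mathrm{Fal}}}
\newcommand\End{\operatorname{End}}
\newcommand\vol{\widehat{\operatorname{vol}}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcor}[bigtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Height of the Ceresa Cycle in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ceresa cycle, Gross--Schoen cycle, heights, Arakelov theory, Hodge index conjecture, moduli space of curves}
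\maketitle

\section{Introduction}

The subject of this paper is the sign of the height of the cycle $X-X^-$ in the jacobian of a curve $X$. Throughout, $X$ is a smooth projective curve of genus $g\ge2$ over a field $K$, which is a number field or a function field of one variable in any characteristic.

The archimedean part of this height was studied by Hain and Reed \cite{HR}. They compared the metrized biextension bundle over $\M_g$ with the $(8g+4)$th power of the Hodge line bundle, and so obtained a function $\beta_g$ on $\M_g$. The global height was computed by Zhang \cite{Z2}. Choose a class $\xi$ with $(2g-2)\xi$ canonical and use it as base point. Then the height of $X-X^-$ is a positive multiple of the Beilinson--Bloch height $h(X)$ of the Gross--Schoen cycle $\Delta_\xi$ in $X^3$, and
\begin{equation}\label{zhang}
h(X)=\frac{2g+1}{2g-2}\,\omega^2-\varphi .
\end{equation}
Here $\omega$ is the admissible canonical bundle of \cite{Z1} and $\varphi$ is a sum of local invariants, one for each place of $K$.

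The standard conjectures of Grothendieck and Gillet--Soul\'e predict that $h(X)\ge0$. Over a number field one expects equality only when $\Delta_\xi$ is torsion in the Chow group. This is Zhang's conjecture \cite[Conj.~1.4.1]{Z2}. We prove it for every curve of large genus. Denote by $\gamma(X)$ the least genus of a quotient of $X_{\overline K}$ by an involution, and put $\gamma(X)=g$ if there is no involution.

\begin{bigtheorem}\label{main}
There are absolute constants $g_0$ and $c>0$ such that, for all $K$ and all curves $X$ over $K$ of genus $g\ge g_0$,
$$
h(X)\ \ge\ c\,\frac{\gamma(X)}{g}\,\omega^2 .
$$
In particular, $h(X)\ge0$.
\end{bigtheorem}

Non-negativity was known over function fields of characteristic $0$, by Hodge theory, and for hyperelliptic curves, where $\Delta_\xi$ is torsion \cite{GS}. For arbitrary curves, Wilms \cite{W1}, improving on de~Jong \cite{dJ2}, proved that
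\begin{equation}\label{wilms}
\omega^2\ge\frac{g-1}{2g+1}\,\varphi
\end{equation}
(see \cite{LSW} for function fields). This is half of the conjectured bound. Gao and Zhang \cite{GZ} proved that $h\ge\epsilon\, h_\Fal-c'$ on a dense open subset of $\M_g$ over $\Q$, where $h_\Fal$ is the Faltings height. Dong \cite{Dong} has recently shown that the geometric part of the corresponding adelic line bundle is nef. Neither result determines the sign of $h$ at a given point of $\M_g(\overline\Q)$.

Yuan \cite[Thm.~1.4]{Y3} proved that $\omega^2$ is at least a positive constant, depending on $g$, times $\max(h_\Fal,1)$. Hence:

\begin{bigcor}
If $g\ge g_0$, there is $c(g)>0$ such that
$$
h(X)\ge c(g)\max(h_\Fal(X),1)
$$
for every non-hyperelliptic curve $X$ of genus $g$ over $\overline\Q$. In particular, Zhang's conjecture holds over number fields in genus $g$, including its case of equality, and $h$ has the Northcott property on the whole complement of the hyperelliptic locus.
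\end{bigcor}

Hain and Reed observed that the Chern class of their bundle is the divisor class in Moriwaki's inequality \cite{M1}. By \cite[\S1.4]{Z2},
$$
\tfrac23(g-1)\,h(X)=(8g+4)\Big(h_\Fal(X)-\sum_v\lambda(X_v)\Big)
$$
for certain local invariants $\lambda$. De~Jong \cite{dJ1} showed that $(8g+4)\lambda=\beta_g$ at archimedean places; we use this to fix the additive constant in $\beta_g$. Cinkir \cite{C} showed that $(8g+4)\lambda\ge g\delta_0+\sum4i(g-i)\delta_i$ at the other places, where $\delta_i$ counts the nodes of type $i$. So we obtain the arithmetic form of Moriwaki's inequality. (Sums over places carry the usual weights.)

\begin{bigcor}
If $g\ge g_0$, then
$$
(8g+4)h_\Fal(X)\ge\sum_{v\nmid\infty}\Big(g\,\delta_0(X_v)+\sum_{i=1}^{[g/2]}4i(g-i)\,\delta_i(X_v)\Big)+\sum_{v\mid\infty}\beta_g(X_v).
$$
\end{bigcor}

Since $h(X)=0$ when $\gamma(X)=0$, Theorem~\ref{main} follows at once from the next two results.

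\begin{bigtheorem}\label{invol}
For each $\epsilon>0$ there are $c>0$ and $g_1$ such that, if $g\ge g_1$ and $h(X)<c\,\omega^2$, then $\gamma(X)\le\epsilon g$.
\end{bigtheorem}

\begin{bigtheorem}\label{double}
For each $\epsilon>0$ there is $\epsilon'>0$ such that, if $X$ has an involution whose quotient has genus $\gamma$ with $1\le\gamma\le\epsilon' g$, then $h(X)\ge(\frac32-\epsilon)\frac{\gamma}{g}\,\omega^2$.
\end{bigtheorem}

Here is the plan. The number $h(X)$ is the cube of the Poincar\'e bundle on $X\times X$. In Section~\ref{volume} we bound it from below by a volume argument, provided that no curve in $X\times X$ meets the diagonal too often. Curves that do have bounded degree. In Sections~\ref{corr} and~\ref{exist} we apply the Hodge index theorem on them, and find that each makes a definite positive contribution to $h(X)$ unless it is the graph of an almost hyperelliptic involution. Such involutions are treated in Section~\ref{covers}. All three steps need estimates for the Green function that are uniform in the genus, and these occupy Sections~\ref{size}--\ref{test}.

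We have not computed $g_0$, and the conjecture remains open for $g<g_0$. Some restriction on $g$ is needed for the strict positivity in Theorem~\ref{main}, as there are non-hyperelliptic curves of small genus with $\Delta_\xi$ torsion \cite{LS,QZ}.

\section{Preliminaries}\label{prelim}

The notation $a\lesssim b$ means that $a\le Cb$ for an absolute constant $C$. We write $\lesssim_\eta$ if $C$ may depend on $\eta$. Intersection numbers are normalized to be invariant under finite extensions of $K$, which we make freely. All adelic line bundles are integrable \cite{YZ}. They are written additively and may have real coefficients. Subscripts $1,2$ denote pullback from the factors of a product.

A family of functions $f=(f_v)$ is identified with the trivial bundle with $-\log\|1\|_v=f_v$, and a real number with a constant bundle of that degree. \emph{In global formulas, integrals and local invariants are summed over all places.} At a non-archimedean place we work on skeleta, and extend functions from a skeleton by retraction. For $X$ we use the dual graph of the stable model.

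On a Riemann surface, $dd^c=\frac i\pi\del\overline\del$, and $\alpha\overline{\alpha'}$ denotes the measure $\frac i\pi\alpha\wedge\overline{\alpha'}$. On a graph, $\del$ and $\overline\del$ both denote the derivative, $dd^c$ is the second derivative, and $\alpha\overline{\alpha'}=\alpha\alpha'dx$. Put $|df|^2=|\del f|^2$, and call $\|df\|^2=\int|df|^2$ the energy of $f$.

By the Hodge index theorem, $\|R\|^2:=-R^2$ is a positive semidefinite form on adelic line bundles of degree $0$ on a curve. In particular,
\begin{equation}\label{hodge}
\Big|\int f\,c_1(R)\Big|\le\|R\|\,\|df\|.
\end{equation}

Let $\mu$ be the Arakelov or admissible probability measure on $X$. Let $G$ be its Green function, so that $G_y=G(\cdot,y)$ satisfies $dd^cG_y=\mu-\delta_y$ and $\int G_y\,\mu=0$. It metrizes the diagonal $\Delta$. For a measure $\nu$, put $G_\nu=\int G_y\,\nu(dy)$ and $G(\nu,\nu')=\int G_\nu\,\nu'$. This form is positive semidefinite.

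Let $J$ be the jacobian, and put $j(x)=x-\xi$. If $T$ is a smooth projective curve, a \emph{map} $u:T\to J_\R$ is a real linear combination of morphisms to $J$. A finite morphism $p:T\to X$ is identified with the map $j\circ p$. Given maps $u,u'$ from $T,T'$, let $P(u,u')$ be the pullback to $T\times T'$ of the canonically metrized Poincar\'e bundle, with the sign of the Deligne pairing. When $T=T'$, let $R(u,u')$ be its restriction to the diagonal. For $A\in\End(J)_\R$ put
\begin{gather*}
P(u)=P(u,j),\qquad P_A=P(Aj),\qquad P=P(j),\\
\Theta(u)=-R(u,u),\qquad \Theta_A=-R(Aj,j),\qquad \Theta=\Theta(j).
\end{gather*}
Write $A^\dagger$ for the Rosati adjoint, $\|A\|$ for the operator norm, and $\tau(A)$ for the trace on $H^1$ divided by $2g$. Thus $\deg\Theta_A=2g\,\tau(A)$. With $\theta=\Theta/2g$ we have
$$
P=\Delta-\theta_1-\theta_2+\theta^2,\qquad c_1(\Theta)=2g\mu,\qquad W:=\Theta^2=\frac g{g-1}\,\omega^2 .
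$$

We use the following standard properties of the N\'eron--Tate pairing (cf.\ \cite[\S2]{Z2}, \cite[\S2]{Y3}).
\begin{itemize}
\item The bundles $\Theta(u)$ and $\Theta(u)_1+\Theta(u')_2\pm2P(u,u')$ are nef.
\item The Deligne pairing of $P(u)$ and $P(u')$ along $X$ is $R(u,u')$. That of $P(Ap)$ and $P(A'q)$ along $T$ is $-\Theta_{A'q_*p^*A^\dagger}$.
\item If $b$ is a constant map, then $R(b,j)\,\Theta=0$ and $\|R(b,j)\|^2=\Theta(b)$.
\end{itemize}

Define measures on $T\times X$ by
$$
m(u,u')=-c_1(P(u))\,c_1(P(u')),\qquad m(u)=m(u,u),\qquad m=m(j).
$$
The projection of $m(u,u')$ to $T$ is $-c_1(R(u,u'))$. Zhang's invariant is $\varphi=\int G\,m$.

Let $\alpha_i$ be an orthonormal basis of the holomorphic forms on $X$, or of the harmonic $1$-forms on its skeleton. These come from $J$ or its tropicalization, so we may set $B(u)=\sum u^*\alpha_i\otimes\overline\alpha_i$. A \emph{test function} on $T\times X$ is a finite sum of products $f\otimes f'$ of smooth functions, or of piecewise smooth functions on skeleta.

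\begin{lemma}\label{measures}
The measure $m(u)-2|B(u)|^2$ is zero at an archimedean place, and is non-negative and supported on pairs of vertices otherwise. The product of $c_1(P(u))$ with the curvature of a bundle pulled back from a factor is zero. For a test function $F$,
$$
c_1(P(u))\,dd^cF=2\Re\big(B(u)\,\overline{\mixed F}\big),\qquad
(dd^cF)^2=2\,dd^c_1F\,dd^c_2F-2|\mixed F|^2 .
$$
\end{lemma}

\begin{proof}
At an archimedean place this is a direct computation with $c_1(P(u))$, whose only components are $-B(u)$ and its conjugate.

At a non-archimedean place, the last formula is Zhang's formula for triple products of functions on a product of graphs \cite[\S3.4]{Z2}, integrated by parts in each variable. By Raynaud uniformization (see \cite{Gu}), locally over the product of the skeleta we have
$$
P(u)=\mathcal P-\sum t_i\otimes t_i'.
$$
Here $t_i$ and $t_i'$ are harmonic primitives of $u^*\alpha_i$ and $\alpha_i$, and $\mathcal P$ is a formal line bundle on a product of semistable models, pulled back from the Poincar\'e bundle of the abelian part of $J$.

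The bundle $\mathcal P$ has degree $0$ on every curve of the special fiber that is contracted by a projection, and so on every one-dimensional stratum. Hence its curvature has zero product with $dd^cF$ and with pullbacks from the factors. Its square on a product of two components is $\le0$ by the Hodge index theorem. The remaining assertions follow by polarizing the last formula, since $\sum t_i\otimes t'_i$ is harmonic in each variable.
\end{proof}

In particular, the Cauchy--Schwarz inequality applies to $m(u,u')$ and to $c_1(P(u))\,dd^cF$.

Now intersect with the graph of $p:T\to X$, using the induction formula of \cite{CT}. Denoting the coordinates on $T\times X$ by $(y,z)$, we get
\begin{multline}\label{triple}
P(p)P(u)P(u')=R(p,u)R(p,u')-\int G(p(y),z)\,m(u,u')\\
-\big((p^*\theta)_1+\theta_2-\theta^2\big)P(u)P(u').
\end{multline}
For commuting symmetric $A,A'$ this reads
\begin{equation}\label{triple2}
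PP_AP_{A'}=\Theta_A\Theta_{A'}-\int G\,m(Aj,A'j)+\frac1g\,\Theta\,\Theta_{AA'}-\frac{\tau(AA')}{2g}\,W .
\end{equation}
Comparing with \eqref{zhang}, we recover Zhang's formula $h:=h(X)=P^3=\frac{2g+1}{2g}W-\varphi$. In the same way, at each place and for each test function $F$,
\begin{equation}\label{stokes}
\int F\,m(p,u)=-\int_TF(y,p(y))\,c_1(R(p,u))-\int G(p(y),z)\,c_1(P(u))\,dd^cF .
\end{equation}

\section{The Size of the Green Function}\label{size}

In this section and the next two we work at a single place. Hyperbolic geometry was applied to $G$ and $\varphi$ by Yu, Yuan and Zhou \cite{YYZ}. Their bounds lose powers of $g$, which we cannot afford.

On a graph, let $d$ be the path metric, $\rho$ the length measure and $\nu_0$ the canonical divisor. The mass of $\nu_0$ at a vertex is at least a third of the valence. The open edges will be called \emph{tubes}. Put $\kappa=0$.

On a Riemann surface, start with the hyperbolic metric. In the collar of each closed geodesic of length $<1$, rescale the part of circumference $\le1$ conformally to a flat cylinder of circumference $1$. These cylinders are the \emph{tubes}. Let $d$ and $\rho$ be the resulting distance and area, and put $\kappa=\log^+(1/d)$. Every point is the center of a holomorphic chart, defined on the unit disk, in which the metric is comparable to the Euclidean one with absolute constants. The metric is locally a maximum of two non-positively curved metrics. So the curvature $\nu_0$ of the metric it induces on the canonical bundle is a positive measure, and $\rho\lesssim\nu_0$ outside the tubes.

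We have
\begin{equation}\label{mass}
g\mu(\text{tube})\lesssim1,\qquad\text{and}\qquad g\mu\lesssim\rho\ \text{ on a Riemann surface.}
\end{equation}
Indeed, away from vertices $g\mu$ is the supremum of $|\alpha|^2$ over forms of norm $1$. The mean value inequality gives the second bound. On a tube of length $\ell$, Laurent expansion gives $g\mu\lesssim(\ell^{-1}+e^{-t})\rho$ at distance $t$ from the ends. On an edge, $g\mu\le\rho/\ell$.

Integration by parts shows that
\begin{equation}\label{flux}
\int_{a<G_y<b}|dG_y|^2\le b-a .
\end{equation}
On a graph $G_y$ is $1$-Lipschitz. On a Riemann surface, with $\overline G=G-\kappa$,
\begin{equation}\label{lip}
|dG_y|(x)\lesssim1+\frac1{d(x,y)},\qquad |\overline G(x,y)-\overline G(x',y)|\lesssim1+d(x,x').
\end{equation}
To see this, apply \eqref{flux} and the $L^4$ Sobolev inequality, in a chart, to the truncations of $G_y$ about its median $M$. The set where $|G_y-M|>t$ has area $\lesssim t^{-2}$, so $G_y-M$ is bounded in $L^1$. Its Laplacian is a point mass plus a bounded function. Hence, once the logarithmic pole is removed, its gradient is bounded on the disk of radius $1/2$.

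On a graph put $r(y)=G(y,y)$. On a Riemann surface put $r(y)=\overline G(y,y)+C_0$, where $C_0$ is a large absolute constant. Let $\nu^y$ be $\delta_y$ in the first case, and the uniform probability measure on the circle of radius $1/2$ in a chart at $y$ in the second. On a Riemann surface \eqref{lip} gives
$$
0\le G(\nu^y,\nu^y)=\overline G(y,y)+O(1),
$$
so we may assume that $r\ge1$. We also see that $G\ge\kappa-O(1)$ where $d\le1$. In both cases set
$$
s=r+\int r\,\mu,\qquad \sigma=g\int s\,\mu .
$$
Thus $\sigma\ge g$ at an archimedean place, and $\sigma=0$ at a place of good reduction.

\begin{proposition}\label{green}
We have $G\ge-\sigma/g$ and $|G(x,y)|\le s(y)+\kappa(x,y)$. Moreover, writing $\ell$ for the length of a tube,
$$
\|ds\|^2+\int s\,\nu_0+\sum_{\mathrm{tubes}}(\ell+\max s)\lesssim\sigma .
$$
In particular, $\rho(X)\lesssim\sigma$.
\end{proposition}

\begin{proof}
Since $G_y$ is subharmonic away from $y$, we have $G(x,y)\le r(y)+\kappa(x,y)$. The function $G_y-G_w$ is superharmonic away from $w$. On a graph this gives
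$$
G(y,z)-G(w,z)\ge G(y,w)-r(w).
$$
On a Riemann surface it gives
$$
G(y,z)-\overline G(w,z)\ge\overline G(y,w)-\overline G(w,w)-O(1),
$$
as this holds for $d(z,w)\le1$ by \eqref{lip}. Integrating over $w$, we get $G\ge-\int r\mu$. The first two assertions follow.

The definition of the admissible metric on $\omega$ says that $dd^cs=\nu_0-(2g-2)\mu$. So
$$
\|ds\|^2+\int s\,\nu_0=(2g-2)\int s\,\mu\le2\sigma .
$$
Let $x$ be a point in the middle of a tube, $y$ a point at one end, and $E$ the energy of $s$ on the tube. Pair the tent function of the tube, which has energy $\lesssim\ell$, with $\nu^x-\nu^y$. This gives $\ell\lesssim s(x)+s(y)$. On the other hand $\max s\lesssim s(y)+\sqrt{\ell E}$. Hence $\ell+\max s\lesssim s(y)+E$. The sum of the numbers $s(y)$ over all tubes is $\lesssim\int s\,\nu_0$, and the result follows.
\end{proof}

\section{Some Quadratic Inequalities}\label{quadratic}

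For a continuous function $f$ of finite energy, put
$$
H(f)=\frac12\int\big(f(x)-f(y)\big)^2m=2g\int f^2\mu-\int f\otimes f\ m .
$$

\begin{lemma}\label{schur}
We have $H(f)\lesssim\int s\,|df|^2$. If $A\in\End(J)_\R$ is symmetric and non-negative, then $\int G\,m(Aj,j)\lesssim\int s\,c_1(\Theta_A)$.
\end{lemma}

\begin{proof}
Write $G=G_1+G_0$, where $G_1(x,y)=G(\nu^x,\nu^y)$. Then $G_1=\sum f_k\otimes f_k$ for real functions $f_k$ with $\sum f_k^2\lesssim s$. On a graph $G_0=0$. On a Riemann surface $|G_0|\lesssim1+\kappa$. By the mean value property and \eqref{mass}, $|G_0|\lesssim1/g$ beyond a bounded distance from the diagonal. The density $b=g\mu/\rho$ is bounded and has integral $g$. So the kernel
\begin{equation}\label{kernel}
|G_0(x,y)|\sqrt{b(x)b(y)}
\end{equation}
defines an operator of norm $\lesssim1$ on $L^2(\rho)$.

Put $\alpha_i'=(A^{1/2})^*\alpha_i$. By \eqref{stokes} and Lemma~\ref{measures},
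\begin{equation}\label{bessel}
\int f^2c_1(\Theta_A)-\int f\otimes f\ m(Aj,j)=2\sum_iG\big(\alpha_i'\overline{\del f},\,\overline{\alpha_i'}\del f\big)\ge0 .
\end{equation}
For $A=1$ the left side is $H(f)$. By Bessel's inequality, $G_1$ contributes
$$
2\sum_{i,k}\Big|\int f_k\,\alpha_i\overline{\del f}\Big|^2\le2\int\sum_kf_k^2\,|df|^2
$$
to the right side. The bound on \eqref{kernel} shows that $G_0$ contributes $\lesssim\|df\|^2$. This proves the first assertion.

For the second, apply \eqref{bessel} to each $f_k$ to bound the contribution of $G_1$. For $G_0$, note that the density of $|m(Aj,j)|$ is at most $\sqrt{b(x)b(y)b_A(x)b_A(y)}$, where $b_A=c_1(\Theta_A)/\rho$, and use \eqref{kernel} again.
\end{proof}

\begin{corollary}\label{subharm}
If $0\le\phi\le M$ is continuous and $dd^c\phi\ge-\nu$ for a probability measure $\nu$, then
$$
\|d\phi\|^2\le M\qquad\text{and}\qquad H(\phi)\lesssim M\int s\,\nu+M^{3/2}\sigma^{1/2}.
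$$
\end{corollary}

\begin{proof}
We have $\|d\phi\|^2=-\int\phi\,dd^c\phi\le M$. Similarly,
$\int s|d\phi|^2\le\int s\phi\,\nu+M\|ds\|\,\|d\phi\|$.
\end{proof}

The main nuisance in what follows is that $G$ takes negative values. The bound $G\ge-\sigma/g$ is too weak, since $m$ has mass $2g$. The next result replaces it.

\begin{proposition}\label{distance}
There is a continuous symmetric function $D\ge0$ on $X\times X$, satisfying the triangle inequality, such that $G\ge-D$ and
$$
\int D^2m\lesssim g^{-6/5}\sigma^2,\qquad \|dD(p,q)\|^2\lesssim(\deg p+\deg q)\,g^{-4/5}\sigma
$$
for all finite morphisms $p,q:T\to X$. In particular, $\int D\,m\lesssim g^{-1/10}\sigma$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{L1}
G(y,z)\ge-\int|G_y-G_z|\,\mu .
\end{equation}
Let $y\ne z$ and $f=\min(G_y,G_z)$. Since $dd^cf\le\mu$, we can write $f=G_\nu-a$, where $\nu$ is a probability measure and $a=\frac12\int|G_y-G_z|\mu$. Then
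$$
G(y,z)=f(y)=\int G_y\,\nu-a\ge\int f\,\nu-a=G(\nu,\nu)-2a\ge-2a .
$$

Now put $M=g^{-4/5}\sigma$ and $\phi_w=(M-G_w)_+$. Define
\begin{align*}
t(y)&=\int(G_y-M)_+\,\mu=\int\phi_w(y)\,\mu(dw)-M,\\
D(y,z)&=t(y)+t(z)+\int|\phi_w(y)-\phi_w(z)|\,\mu(dw).
\end{align*}
Then $G\ge-D$ by \eqref{L1}. We have $0\le\phi_w\le2M$ and $dd^c\phi_w\ge-\mu$. By Corollary~\ref{subharm}, $\|d\phi_w\|^2\le2M$, which gives the energy bound, and $H(\phi_w)\lesssim g^{-6/5}\sigma^2$.

It remains to bound $g\int t^2\mu$. As $G_y$ has mean zero, $t\le\sigma/g$. The set $\{s>M\}$ has $\mu$-measure at most $g^{-1/5}$. Outside it, $t(y)\le\int\kappa(\cdot,y)\mu\lesssim\sigma/g^2$. So $g\int t^2\mu\lesssim g^{-6/5}\sigma^2$.
\end{proof}

\section{A Fundamental Test Function}\label{test}

We shall gain positivity by perturbing metrics in the direction of $G$. For this we need an approximation to $G$ with controlled derivatives. Let $\eta>0$ be small, with $1/\eta$ an integer.

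\begin{proposition}\label{testfn}
There are probability measures $\nu_i$, a finite partition of unity $\chi_i$ by smooth (or model) functions, and a function $e\ge0$ with $g\int e\,\mu\lesssim\sqrt\eta\,\sigma$, such that $F=\sum G_{\nu_i}\otimes\chi_i$ has the following properties.
\begin{enumerate}
\item We have $|F(x,y)|\lesssim|G(x,y)|+e(y)$ and $F(y,y)\ge r(y)-e(y)$. Also $\int|G-F|\,m\lesssim\sqrt\eta\,\sigma$.
\item For finite morphisms $p,q:T\to X$, the numbers
$$
\int(|G|+|F|)(p(y),z)\,\big|\mixed F(q(y),z)\big|^2\qquad\text{and}\qquad\|dF(q,p)\|^2
$$
are $\lesssim_\eta(\deg p+\deg q)\,\sigma$.
\item The numbers
$$
\int F\,(dd^cF)^2\qquad\text{and}\qquad g\int\big(\|dF(\cdot,w)\|^2+\|dF(w,\cdot)\|^2\big)\,\mu(dw)
$$
are $\lesssim_\eta\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a graph, cut each edge, of length $\ell$, into $1/\eta$ \emph{cells} $U$ of size $l_U=\eta\ell$. Let the $\nu_i$ be the point masses at the vertices of this subdivision, and the $\chi_i$ their hat functions. Put $e=\eta\ell$ on the open edge and $e=0$ at the original vertices. Then $|G-F|\le e(y)$, and (1) follows.

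On a Riemann surface, call a tube \emph{long} if $\ell\ge\eta^{-2}$. Cut each long tube into $1/\eta$ cylindrical cells of size $l_U=\eta\ell$, and choose a point $x_i$ on each bounding circle. In the complement of the long tubes choose a maximal $\eta/2$-separated set of further points $x_i$. The $\eta$-disks about these, with the long tubes removed, are the remaining cells, and have size $l_U=1$.

Let $\nu_i$ be a smooth probability measure of density $\lesssim\eta^{-2}$ on the $\eta$-disk about $x_i$. Choose $\chi_i$ supported in the cell about $x_i$ or, if $x_i$ is on a bounding circle, in the adjacent cylindrical cells and the $\eta$-neighborhood of that circle. We can arrange that the $\chi_i$ depend only on the height in each long tube, and that on each cell
$$
|d\chi_i|\lesssim_\eta l_U^{-1},\qquad |dd^c\chi_i|\lesssim_\eta l_U^{-2}\rho .
$$
Put $e=C\eta\ell$ within distance $\eta$ of a long tube and $e=C\sqrt\eta$ elsewhere, with $C$ a large absolute constant. By \eqref{lip}, $F(y,y)\ge r(y)-e(y)$ and
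$$
|G-F|(x,y)\le e(y)+C\kappa(x,y)\,\mathbf 1_{d(x,y)\le\sqrt\eta}\,.
$$
Where $d\le\sqrt\eta$ we have $G\ge\kappa/2$. By \eqref{mass}, the integral of $\kappa\,m$ over this set is $\lesssim\sqrt\eta\,g$. This proves (1). In both cases the bound for $g\int e\mu$ follows from \eqref{mass} and Proposition~\ref{green}.

In the rest of the proof constants may depend on $\eta$. Put $s_U=\sup_Us$. By Proposition~\ref{green}, $\sum s_U\lesssim\sigma$. For all $x$,
$$
\int_U|G_x|\,\rho\lesssim s_Ul_U,\qquad |F(x,\cdot)|\lesssim s_U\ \text{ on }U .
$$
Boundedly many $\chi_i$ are non-zero on $U$. For two such indices $i,k$, \eqref{lip} and the Poincar\'e inequality give
\begin{equation}\label{poincare}
|G_{\nu_i}-G_{\nu_k}|\lesssim l_U,\qquad\Big|\int f\,(\nu_i-\nu_k)\Big|^2\lesssim l_U\int_{U^*}|df|^2 .
\end{equation}
Here $U^*$ is $U$ on a graph, and a neighborhood of $U$ of bounded radius otherwise. In particular, $G_{\nu_i}-G_{\nu_k}$ has energy $\lesssim l_U$.

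Since $\sum\chi_i=1$, a derivative of $F$ in the second variable involves only these differences. So $U$ contributes $\lesssim s_Ul_U\cdot l_U^{-2}\cdot l_U\deg q$ to the first number in (2). Also $F$ is Lipschitz in each variable with bounded constant, so the second is $\lesssim(\deg p+\deg q)\rho(X)$. This proves (2).

Next, $F+\sigma/g\ge0$ and $\int(dd^cF)^2=0$. By Lemma~\ref{measures},
$$
\int F(dd^cF)^2\le2\int(F+\sigma/g)\,|dd^c_1F|\,|dd^c_2F| .
$$
Here $dd_1^cF=\mu-\sum\chi_i(y)\nu_i$ has total variation at most $2$. Moreover, $|dd^c_2F|$ is bounded, independently of $x$, by a sum of measures of bounded mass, one on each cell. So the integral is $\lesssim\sum s_U$.

Finally, $\|dF(\cdot,w)\|^2\le\max F(\cdot,w)\lesssim s(w)+e(w)$. The function $F(w,\cdot)$ is the image of $G_w$ under $f\mapsto\sum\chi_i\int f\nu_i$. By \eqref{poincare}, this operator increases energy by at most a bounded factor. The function $\min(G_w,s(w))$ has energy $\le2s(w)$ by \eqref{flux}. The remainder of $G_w$ lies between $0$ and $\kappa(\cdot,w)$, so its image has bounded energy, and is zero on a graph. Thus $\|dF(w,\cdot)\|^2\lesssim s(w)$, which completes the proof of (3).
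\end{proof}

\begin{corollary}\label{compare}
We have $\sigma\lesssim\varphi\le\int|G|\,m\lesssim\sigma$.
\end{corollary}

\begin{proof}
The last inequality follows from Proposition~\ref{green} and Lemma~\ref{schur}. Put $\varphi'=\int|G|m$. By \eqref{stokes} and Proposition~\ref{testfn},
$$
\sigma=2g\int r\mu\le\varphi'+C\sqrt\eta\,\sigma+C_\eta\sqrt{\sigma\varphi'} .
$$
Fixing a small $\eta$, we get $\sigma\lesssim\varphi'$. By Proposition~\ref{distance}, $\varphi'-\varphi\lesssim g^{-1/10}\sigma$. This proves the result when $g$ exceeds an absolute constant.

For bounded $g$, the Lipschitz bounds give $\sigma\lesssim\rho(X)$. On a graph, $\rho(X)\lesssim\varphi$ is Cinkir's theorem \cite[Thm.~2.11]{C}. On a Riemann surface with hyperbolic systole $l$ we have $\rho(X)\lesssim\max(1,1/l)$, and $\varphi\ge10^{-7}g^{-5/3}\max(1,1/l)$ by \cite{YYZ}.
\end{proof}

On a Riemann surface this contains the bound $g\lesssim\varphi$, which Wilms \cite{W2} has proved by another method and with an explicit constant. Summing over places and using \eqref{wilms}, we obtain the global estimate
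\begin{equation}\label{sigmaW}
\sigma\lesssim\varphi\lesssim W .
\end{equation}
It will be used without further comment. If $W=0$, then $h=0$ and there is nothing to prove. So we assume from now on that $W>0$.

\section{A Volume Inequality}\label{volume}

Put $N=\Theta_1+\Theta_2$ on $X\times X$. We need three facts about adelic $\Q$-line bundles on a projective surface over $K$; see \cite{Y1,Y2,Chen} and \cite[\S5.2]{YZ}.
\begin{itemize}
\item If $L'$ and $L''$ are nef, then $\vol(L'-L'')\ge L'^3-3L'^2L''$ (Siu, Yuan).
\item If $L$ is big and $\epsilon>0$, then on some birational model $L=L'+E$, where $L'$ is nef, $E$ is effective and $L'^3\ge\vol(L)-\epsilon$ (Fujita approximation).
\item If $L'$ and $L''$ are nef, then $(L'L''^2)^3\ge L'^3(L''^3)^2$.
\end{itemize}

The proof below extends Moriwaki's inequality $\vol(L)\ge L^3$ for semipositive $L$ \cite{M2} to bundles that are semipositive only along the fibers of one projection. Yuan's inequality is applied to similar bundles in the proof of Vojta's inequality in \cite{YYZ}.

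\begin{proposition}\label{vol}
Let $L$ be an adelic $\Q$-line bundle on $X\times X$, with ample underlying bundle and $LN^2\ge0$. Suppose that $L+\A_2$ is nef for some nef $\A$ on $X$. Then $L^3\le(LN^2)^3/(N^3)^2$.
\end{proposition}

\begin{proof}
We may assume that $L^3>0$. Let $c$ be a large constant. Put $S=\A_2+c$ and $L_t=L+tS$ for $0\le t\le1$. Then $L_1$ is nef and $L_t^3\ge L^3$.

Suppose that $L_t=L'+E$ with $L'$ nef and $E$ effective. Then
$$
L_t^2S-L'^2S=E(L_t+L')S\ge EL_tS=E(L+\A_2)\A_2+E\big(cL_t+tc\,\A_2-(1-t)\A_2^2\big).
$$
The first term on the right is non-negative. The second is an intersection number on the generic fiber, namely that of $E$ with $cL+2tc\,\A_2-(1-t)(\A^2)[X\times\mathrm{pt}]$. This class is ample when $c$ is large. So $L'^2S\le L_t^2S$.

The first two facts above now give
$$
\vol(L_{t-\epsilon})\ge\vol(L_t)-3\epsilon L_t^2S
$$
whenever $L_t$ is big. Descend from $t=1$ in steps of length $\epsilon$. By induction $\vol(L_t)\ge L_t^3-O(\epsilon)$, and in particular $L_t$ stays big. Hence $\vol(L)\ge L^3$.

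Finally, if $L=L'+E$ as above, then $L'^3(N^3)^2\le(L'N^2)^3\le(LN^2)^3$.
\end{proof}

If $L=aN-M$ and $MN^2=0$, the conclusion says that
\begin{equation}\label{cube}
M^3\ge3a\,NM^2 .
\end{equation}
This applies to $M=P_Z$, where $Z\in\End(J)_\Q$ is symmetric. Thus
\begin{equation}\label{cubeZ}
P_Z^3\ge-6a\,\Theta\,\Theta_{Z^2}\quad\text{if the class $aN-P_Z$ is ample on $X\times X$.}
\end{equation}

\begin{corollary}\label{generic}
There are absolute constants $a_0,c_0>0$ such that, if $g$ is large and the class $a_0N-P$ is ample on $X\times X$, then $h\ge c_0W$.
\end{corollary}

\begin{proof}
Take $F=(F_v)$ from Proposition~\ref{testfn}, with $\eta$ an absolute constant so small that $\int F\,m\ge\varphi/2$. Let $0<t<1$ be rational. We claim that \eqref{cube} holds for $M=P+tF$ and $a=2a_0$.

The bundle $a_0\Theta_1-P+\Theta_2/4a_0$ is nef. At each place choose a constant $c_v$ such that all $\phi_i=c_v-G_{\nu_i}$ are non-negative. The bundles $\theta+\phi_i$ are semipositive. Consider
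$$
\Psi(x,y)=\sum_i\big(\epsilon\,\phi_i(x)^2+\phi_i(x)\chi_i(y)+\epsilon^{-1}\chi_i(y)^2\big),
$$
whose middle terms add up to $c_v-F$. It is a convex function of the $\phi_i$ and $\chi_i$. For small $\epsilon$, its partial derivatives in the $\phi_i$ are non-negative and have sum at most $2$. Writing it as the supremum of its tangent planes, we see that $2\theta_1+\A_2+\Psi$ is semipositive for a sufficiently positive $\A$. It becomes nef after adding a constant to $\A$.

So, when $a_0g\ge1$, Proposition~\ref{vol} applies to $2a_0N-M+t\epsilon\sum\phi_i(x)^2$. As $FN^2=0$, the claim follows on letting $\epsilon\to0$.

By Lemma~\ref{measures} and Proposition~\ref{testfn}, $NPF=0$ and each of $PF^2$, $F^3$, $-NF^2$ is $\lesssim W$. Also $NP^2=-2W$ and $P^2F=-\int F\,m$. Hence \eqref{cube} gives
$$
h\ge\tfrac32t\,\varphi-C(t^2+a_0)W .
$$
Since $\varphi\ge W-h$, it suffices to choose first $t$ and then $a_0$ small.
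\end{proof}

\section{Correspondences of Bounded Degree}\label{corr}

We begin with a crude bound.

\begin{lemma}\label{crude}
If $A$ is symmetric and non-negative, then
$$
P^2P_A\ge\tfrac12\Theta\,\Theta_A-C\tau(A)W
$$
with $C$ absolute. For arbitrary $A$ we have $|P^2P_A|\lesssim\|A\|W$.
\end{lemma}

\begin{proof}
Put $\tau=\tau(A)$. As $\Theta_A$ and $\Theta$ are nef, $\|\Theta_A-\tau\Theta\|^2\le2\tau\,\Theta\,\Theta_A$. By Lemma~\ref{schur} and \eqref{hodge},
$$
\int G\,m(Aj,j)\lesssim\tau\sigma+\sqrt{\sigma\tau\,\Theta\,\Theta_A}.
$$
The first assertion now follows from \eqref{triple2}. For the second, exchanging the factors shows that $P^2P_A=P^2P_{A^\dagger}$. Apply the first assertion to $2\|A\|\pm(A+A^\dagger)$ and use $h\le2W$.
\end{proof}

For the rest of this section and the next, $X$ runs through a sequence of curves, over varying fields, with $g\to\infty$. All other objects vary with $X$. To avoid extracting subsequences, we take the word ``bounded'' and the symbols $O$ and $o$ along a fixed non-principal ultrafilter.

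A \emph{pair} consists of two finite morphisms $p,q:T\to X$ of bounded degrees $n,n'$. To it we attach
$$
A=q_*p^*,\qquad \zeta=-\tau(A)=\frac{\deg R(p,q)}{2g},\qquad\lambda=\frac\zeta n,\qquad u=q+\lambda p .
$$
Then $\|A\|\le\sqrt{nn'}$, and $R(p,u)=R(p,q)-\lambda p^*\Theta$ has degree $0$. If $p\ne q$, the number of their coincidences is $2g\zeta+n+n'$, so that $\zeta\ge-o(1)$.

The norm of $P(q)$ under $p\times1$ is $P_A+P(b)$ for a constant $b$, and $P^2P(b)=0$. So $P(p)^2P(q)=P^2P_A$. Likewise $P(p)P(q)^2=P^2P_{A^\dagger}=P^2P_A$. Therefore \eqref{triple} gives
\begin{multline}\label{pair}
(1+2\lambda)P^2P_A+\lambda\zeta h=-\|R(p,u)\|^2-\int G(p(y),z)\,m(u)\\
+O\big(g^{-1}(W+p^*\Theta\cdot q^*\Theta)\big).
\end{multline}
We would like the integral to be non-negative. This is nearly so for the following pairs.

\begin{definition}
The morphisms $p$ and $q$ are \emph{close} if
$$
p^*\Theta\cdot q^*\Theta=O(W)\qquad\text{and}\qquad\int D(p,q)\,c_1(p^*\Theta)=o(W).
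$$
\end{definition}

The first condition says that $\|p^*\Theta/n-q^*\Theta/n'\|^2=O(W)$, which is an equivalence relation. By \eqref{hodge} and Proposition~\ref{distance}, the measure $c_1(p^*\Theta)$ in the second condition may be replaced by that of any equivalent morphism. Also $\int D(y,y)\,c_1(\Theta)\le2\int D\,m=o(W)$. So the triangle inequality for $D$ shows that closeness is an equivalence relation. It is unaffected by replacing $T$ by a cover of bounded degree.

\begin{proposition}\label{close}
If $\zeta$ is bounded below by a positive constant, then $p$ and $q$ are close.
\end{proposition}

\begin{proof}
Put $S=p^*\Theta\cdot q^*\Theta$. By \eqref{pair}, Lemma~\ref{crude} and the bound $G\ge-\sigma/g$,
$$
\|R(p,q)-\zeta p^*\Theta/n\|^2=O(W+S/g).
$$
The same holds with $p$ and $q$ exchanged. Hence
$$
\frac{2S}{nn'}-O(W)=\|p^*\Theta/n-q^*\Theta/n'\|^2=O(W+S/g).
$$
So $S=O(W)$ and $\|R(p,u)\|^2=O(W)$. By \eqref{hodge} and Proposition~\ref{distance},
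$$
\lambda\int D(p,q)\,c_1(p^*\Theta)=\int D(p,q)\,c_1(R(p,q))+o(W).
$$
At each place, the integral on the right is at most
$$
\int\big(D(p(y),z)+D(q(y),z)\big)\,|m(p,q)|\le2\Big(2g\,nn'\int D^2m\Big)^{1/2}=O(g^{-1/10}\sigma).\qedhere
$$
\end{proof}

Let $G^-\le D$ be the negative part of $G$. If $p$ and $q$ are close, then
\begin{equation}\label{neg}
\int G^-(p(y),z)\,m(q)\le\int D(p,q)\,c_1(q^*\Theta)+n'\int D\,m=o(W).
\end{equation}
By Cauchy--Schwarz, the same holds for $m(u')$ whenever $u'$ is, up to a constant map, a bounded linear combination of boundedly many morphisms close to $p$. So for a close pair \eqref{pair} becomes
\begin{equation}\label{defect}
(1+2\lambda)P^2P_A+\lambda\zeta h=-Q(p,q)+o(W),
\end{equation}
where
$$
Q(p,q)=\|R(p,u)\|^2+\int|G(p(y),z)|\,m(u)\ \ge0 .
$$

Call $Z\in\End(J)_\Q$ \emph{tame} if $Z=c_*+\sum c_iA_i$, where the $A_i$ come from boundedly many close pairs with $p_i\ne q_i$, and $c_*$ and the $c_i$ are bounded and non-negative. A product of tame elements is tame: decompose the fiber products into components and use transitivity.

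\begin{lemma}\label{tame}
Let $Z$ be tame and symmetric, let $(p,q)$ be a close pair, and let $t$ be bounded. Then
\begin{align*}
P(q)\,P((Z-t)p)^2&\le R(q,(Z-t)p)^2+o(W),\\
P(q)\,P(Zp)^2&=P_AP_Z^2+o(W).
\end{align*}
\end{lemma}

\begin{proof}
After replacing $T$ by a cover of bounded degree, the divisor $q_{i*}p_i^*(p(y))$ becomes a sum $\sum_kq_{ik}(y)$, where the morphisms $q_{ik}$ are close to $p$. So $A_ip=\sum_kq_{ik}-b_i$ with $b_i$ constant. The first assertion now follows from \eqref{triple} and \eqref{neg}, the last term of \eqref{triple} being $O(W/g)$.

In the same way $Ap=\sum q_k-b$. Hence
$$
2gn\,\Theta(b)=p^*\Theta\cdot\Theta\Big(\sum q_k-Ap\Big)=O(W).
$$
The two sides of the second assertion differ by
$$
P(b)P_Z^2=-R(b,j)\big(\Theta_{Z^2}-\tau(Z^2)\Theta\big).
$$
By the Hodge index theorem this is $O\big(\sqrt{\Theta(b)W}\big)=o(W)$.
\end{proof}

\section{The Existence of an Involution}\label{exist}

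In this section we prove Theorem~\ref{invol}. It suffices to consider a sequence of curves with $g\to\infty$ and $h\le o(W)$, and to show that $\gamma(X)=o(g)$. Write $h=-h_-+o(W)$ with $h_-\ge0$.

Let $Z=c_*+\sum c_iA_i$ be tame. Then $\sum c_i\zeta_i=c_*-\tau(Z)$ and $\lambda_i\zeta_i/(1+2\lambda_i)\le\zeta_i/2+o(1)$. So \eqref{defect} gives
\begin{equation}\label{upper}
P^2P_Z\le-\frac{c_*+\tau(Z)}2\,h_--\sum_i\frac{c_i\,Q(p_i,q_i)}{1+2\lambda_i}+o(W).
\end{equation}
We shall construct a $Z$ for which $P^2P_Z$ can also be bounded from below.

\subsection{A Zariski decomposition}

In this subsection, intersection numbers are taken on the surface $X\times X$ over $\overline K$. Put $(A,A')=\tau(A^\dagger A')$ and $|A|^2=(A,A)$, so that $P_A\cdot P_{A'}=-2g(A,A')$.

Let $\Gamma$ be an irreducible curve other than a fiber. Its normalization gives morphisms $p,q$ of degrees $n,n'$, and $\Gamma\equiv P_A+n'\theta_1+n\theta_2$. By adjunction,
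\begin{equation}\label{adj}
\Gamma^2\ge-2g(n+n'),\qquad\text{so that}\qquad\zeta^2\le|A|^2\le n+n'+nn'/g .
\end{equation}

Fix a small rational $a>0$. For large $g$ the class $aN-P$ is big. Let $\sum c_i\Gamma_i$ be the negative part of its Zariski decomposition, and put $Z=1+\sum c_iA_i$. The decomposition is invariant under exchanging the factors. So $Z$ is symmetric, and the nef part is $a'N-P_Z$ with $0\le a'\le a$.

\begin{lemma}\label{zariski}
The element $Z$ is tame, with $c_*=1$, and $\tau(Z^2)\le\tau(Z)\le1$.
\end{lemma}

\begin{proof}
The square of the nef part is at least that of $aN-P$. That is,
$$
8g^2a'^2-2g|Z|^2\ge8g^2a^2-2g .
$$
So $|Z|\le1$ and $a'=a-o(1)$. The nef part is orthogonal to each $\Gamma_i$, so
\begin{equation}\label{orth}
(Z,A_i)=-a'(n_i+n_i').
\end{equation}
Hence $\tau(Z)-|Z|^2=a'\sum c_i(n_i+n_i')$. This proves the stated inequalities and bounds the $c_i$. As $\tau(Z)\ge0$, \eqref{orth} also shows that no $\Gamma_i$ is the diagonal.

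Put $k=\sum(n_i+n_i')$. Since $(\sum\Gamma_i)^2\ge-2gk$, we have
$$
(a'k)^2\le\Big|\sum A_i\Big|^2\le k+k^2/4g .
$$
So $k$ is bounded.

Let $I$ be the set of those $i$ for which $p_i$ and $q_i$ are not close, and let $i\in I$. By Proposition~\ref{close}, $(1,A_i)\ge-o(1)$. If $l\notin I$, then $q_i$ and $q_l$ are not close on any component of the fiber product of $p_i$ and $p_l$. So $(A_l,A_i)\ge-o(1)$ for the same reason.

It follows that $Z_I=\sum_{i\in I}c_iA_i$ satisfies $(Z,Z_I)\ge|Z_I|^2-o(1)$. By \eqref{orth}, $c_i=o(1)$ for all $i\in I$. But then $(Z,A_i)\ge-o(1)$ for $i\in I$, contrary to \eqref{orth}. So $I$ is empty.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{small}
With $C$ absolute,
$$
\sum_i\frac{c_i\,Q(p_i,q_i)}{1+2\lambda_i}\le Ca^{1/3}W+o(W).
$$
\end{proposition}

\begin{proof}
Put $\tau=\tau(Z)$. By \eqref{upper}, it is enough to prove that
\begin{equation}\label{lower}
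P^2P_Z\ge-\frac\tau2\,h_--Ca^{1/3}W-o(W).
\end{equation}
Applied to the tame element $Z^2$, \eqref{upper} gives $P^2P_{Z^2}\le o(W)$.

Suppose first that $\tau\le a^{2/3}$, and put $t=a^{1/3}$. Lemma~\ref{crude}, applied to $(Z+t)^2$, gives
$$
P^2P_{Z^2}+2t\,P^2P_Z+t^2h\ge-Ct^2W .
$$
This implies \eqref{lower}.

Now suppose that $\tau\ge a^{2/3}$. Lemma~\ref{crude}, applied to $Z^2$, gives $\Theta\,\Theta_{Z^2}\lesssim W$. As $2aN-P_Z$ is ample, \eqref{cubeZ} gives $P_Z^3\ge-CaW$.

Let $R_i=R(q_i,Zp_i)$ and $N_i$ be the restrictions of $P_Z$ and $N$ to the normalization of $\Gamma_i$. By \eqref{orth}, $R_i-a'N_i$ has degree $0$, so that $R_i^2\le2a'R_iN_i$. By the projection formula and symmetry,
$$
\sum c_iR_iN_i=2\,\Theta\,\Theta_{Z-Z^2}\le W/2,
$$
since $Z-Z^2\le1/4$. Lemma~\ref{tame} now gives $\sum c_iP_{A_i}P_Z^2\le aW+o(W)$. Therefore
$$
PP_Z^2=P_Z^3-\sum c_iP_{A_i}P_Z^2\ge-CaW-o(W).
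$$

Finally, $R(j,(Z-\tau)j)$ has degree $0$. So Lemma~\ref{tame}, with $p=q$ the identity, gives $P(P_Z-\tau P)^2\le o(W)$. That is,
$$
2\tau\,P^2P_Z\ge PP_Z^2+\tau^2h-o(W).
$$
Dividing by $2\tau$, we obtain \eqref{lower}.
\end{proof}

\subsection{End of the proof}

By Corollary~\ref{generic}, the class $a_0N-P$ is not ample. By the Nakai--Moishezon criterion, there is an irreducible curve $\Gamma$ with $(a_0N-P)\cdot\Gamma\le0$. It is not a fiber, and $\zeta\ge a_0(n+n')$. By \eqref{adj} its degrees are bounded.

If $a\le a_0/2$, then $(aN-P)\cdot\Gamma\le-ga_0(n+n')$. By \eqref{adj} again, $\Gamma$ occurs in the negative part of $aN-P$ with coefficient at least $a_0/2$. So does its transpose. Since $a$ is arbitrary, Proposition~\ref{small} shows that
\begin{equation}\label{bothsmall}
Q(p,q)=o(W)\qquad\text{and}\qquad Q(q,p)=o(W).
\end{equation}

\begin{lemma}
We have $\zeta^2=nn'+o(1)$.
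\end{lemma}

\begin{proof}
Put $\lambda'=\zeta/n'$ and $u'=p+\lambda'q$. Take $F$ from Proposition~\ref{testfn}, with $\eta$ small and fixed, and put $F'(y,z)=F(q(y),z)$. Apply \eqref{stokes} to $F'$. By \eqref{hodge}, Cauchy--Schwarz and Proposition~\ref{testfn}(2), both terms on the right are $O\big(\sqrt{Q(p,q)W}\big)$. So
$$
\int F'm(p,u)=o(W).
$$
Since $p=u'-\lambda'q$ and $u=(1-\lambda\lambda')q+\lambda u'$, we have
$$
m(p,u)=-\lambda'(1-\lambda\lambda')\,m(q)+(1-2\lambda\lambda')\,m(u',q)+\lambda\,m(u').
$$
By Proposition~\ref{testfn}(1) and \eqref{bothsmall},
$$
\int|F'|\,m(u')=O(\sqrt\eta\,W)+o(W),\qquad\int|F'|\,m(q)=O(W),
$$
with constants independent of $\eta$. On the other hand,
$$
\int F'm(q)=n'\int F\,m\ge\varphi/2\ge W/4 .
$$
Hence $\lambda'(1-\lambda\lambda')=O(\eta^{1/4})+o(1)$. As $\lambda'\ge a_0$ and $\eta$ is arbitrary, $\lambda\lambda'=1+o(1)$.
\end{proof}

One of $p$ and $q$ is separable, say $p$. The Riemann--Hurwitz and adjunction formulas give $\Gamma^2\ge-(2g-2)n'$, so that
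$$
\zeta^2\le|A|^2\le n'+o(1).
$$
By the lemma, $n=1$ and $|A+\zeta|^2=|A|^2-\zeta^2=o(1)$. So $\Gamma$ is the graph of a morphism $q:X\to X$, and $\tau(A^2)=n'+o(1)$. If $q\circ q$ were not the identity, we would have $\tau(A^2)\le o(1)$. So $q$ is an involution and $\tau(A)=-1+o(1)$. Its quotient has genus $g(1+\tau(A))/2=o(g)$. This proves Theorem~\ref{invol}.

\section{Double Covers}\label{covers}

It remains to prove Theorem~\ref{double}. Here errors of size $o(W)$ are too large, and we use exact formulas.

Let $\iota$ be an involution, with quotient $f:X\to Y$ of genus $\gamma\ge1$. Put $\beta=\gamma/g$. In this section $o(1)$ denotes a function of $\beta$ alone that tends to $0$ with $\beta$. Let $\pi_\pm=(1\pm\iota_*)/2$, and abbreviate
$$
P_\pm=P_{\pi_\pm},\qquad\Theta_\pm=\Theta_{\pi_\pm},\qquad m_\pm=m(\pi_\pm j),\qquad m_{+-}=m(\pi_+j,\pi_-j).
$$
Invariants of $Y$ carry the subscript $Y$; note that $\varphi_Y=0$ when $\gamma=1$. We have $c_1(\Theta_+)=2\gamma\mu_+$, where $\mu_+=f^*\mu_Y/2$. Put $I=G(\mu_+,\mu_+)$, so that
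\begin{equation}\label{transfer}
\Big|\int\psi\,(\mu-\mu_+)\Big|\le\sqrt I\,\|d\psi\|
\end{equation}
for all $\psi$. The Green function of $\mu_+$ is
$$
G'(x,y)=G(x,y)-G_{\mu_+}(x)-G_{\mu_+}(y)+I,
$$
and it satisfies
\begin{equation}\label{trace}
G'(x,y)+G'(x,\iota y)=G_Y(fx,fy).
\end{equation}

\begin{proposition}\label{cross}
At every place, $\beta\int G\,m_{+-}\le o(1)\,(\varphi_Y+\gamma^2I+\beta^2\sigma)$.
\end{proposition}

\subsection{Proposition~\ref{cross} implies Theorem~\ref{double}}

Under $\iota\times1$ the bundle $P_+$ is invariant and $P_-$ changes sign. So $h=PP_+^2+3PP_+P_-$. By \eqref{hodge}, $\|\Theta_+-\beta\Theta\|^2\ge4\gamma^2I$. That is,
$$
2\beta\,\Theta\,\Theta_+\ge V:=\Theta_+^2+\beta^2W+4\gamma^2I .
$$
Now \eqref{triple2} gives
$$
h\ge\frac{3V}{2\beta}-2V-\int G\,m_+-3\int G\,m_{+-}.
$$
By \eqref{trace}, $\int G\,m_+=\varphi_Y/2+2\gamma I$. If $\gamma\ge2$, then $\Theta_+=\frac12f^*\Theta_Y(j_Y+b)$ for a constant $b$. Hence
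$$
2\Theta_+^2=W_Y+4(\gamma-1)\Theta_Y(b)\ge W_Y .
$$
So $\varphi_Y\lesssim V$ by \eqref{wilms}. Granting the proposition, we obtain
$$
h\ge\big(\tfrac32-o(1)\big)V/\beta\ge\big(\tfrac32-o(1)\big)\beta W,
$$
as required.

\subsection{Quotients of genus at least two}

Fix a place, and put $M=-\inf G'$ and $M_Y=-\inf G_Y$.

\begin{lemma}
If $\beta$ is small, then $M\lesssim M_Y+I+\sigma/g^2$.
\end{lemma}

\begin{proof}
We may assume that $M$ exceeds a large multiple of $M_Y+I$. Choose $y$ such that $\phi=(-G'_y)_+$ attains the value $M$, and put $\psi=\phi-\phi\circ\iota$.

We have $dd^c\phi\ge-\mu_+$. So $\phi+\phi\circ\iota$ descends to a function on $Y$ whose $dd^c$ is $\ge-\mu_Y$, and whose mean is therefore at least $M-M_Y$. By \eqref{trace}, $\min(\phi,\phi\circ\iota)\le M_Y/2$. Hence $\int|\psi|\mu_+\ge M-2M_Y$. Since $\|d\psi\|^2\le4M$, \eqref{transfer} gives $\int|\psi|\mu\ge M/2$.

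The function $\psi$ is odd, and $|m_{+-}|$ has mass at most $2g\sqrt\beta$. So
$$
4H(\phi)\ge H(\psi)=2g\int\psi^2\mu-2\int\psi\otimes\psi\ m_{+-}\ge gM^2/4 .
$$
By Corollary~\ref{subharm} and \eqref{transfer}, $H(\phi)\lesssim M\sigma/g+M^{3/2}\sigma^{1/2}$. So $M\lesssim\sigma/g^2$.
\end{proof}

The measure $m_{+-}$ is odd in each variable, so it sees only
$$
G^{\rm odd}(x,y)=\tfrac12\big(G'(x,y)-G'(x,\iota y)\big).
$$
By \eqref{trace}, $|G^{\rm odd}|\le\frac12G_Y+M$. Thus
\begin{equation}\label{oddbound}
\int G\,m_{+-}\le\int|G_Y|\,|m_{+-}|+2\gamma\beta^{-1/2}M .
\end{equation}

Let $\gamma\ge2$. By Proposition~\ref{green} for $Y$, we have $M_Y\le\sigma_Y/\gamma$ and $|G_Y|\le s_Y+\kappa_Y$. By Cauchy--Schwarz and \eqref{transfer},
$$
\Big(\int s_Y|m_{+-}|\Big)^2\le2\sigma_Y\cdot2g\int s_Y\,\mu\lesssim\beta^{-1}\sigma_Y(\sigma_Y+\gamma^2I).
$$
At an archimedean place $\int\kappa_Y^2m_+\lesssim\gamma$, so that
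$$
\int\kappa_Y|m_{+-}|\lesssim\sqrt{\gamma g}\le\beta^{-1/2}\sigma_Y .
$$
As $\sigma_Y\lesssim\varphi_Y$ by Corollary~\ref{compare}, this proves Proposition~\ref{cross}, with $O(\sqrt\beta)$ in place of $o(1)$.

If $\gamma=1$ and $Y$ has good reduction at a non-archimedean place, then $M_Y=0$ and $G_Y$ vanishes on the support of $m_{+-}$. So \eqref{oddbound} settles this case as well.

\subsection{Elliptic quotients}

Finally, let $\gamma=1$. There are two cases left. If the place is non-archimedean, the skeleton of $Y$ is a circle; let $l$ be its length and put $\varepsilon=0$. If it is archimedean, let $l$ be the imaginary part of the period of $Y$ in the standard fundamental domain, and put $\varepsilon=1$. With $U=\sigma/g+gI$, we must show that $\int G\,m_{+-}\le o(1)U$.

We first show that
\begin{equation}\label{large}
l+\varepsilon\log g\lesssim U .
\end{equation}
Let $x\to y$ in \eqref{trace}, use Proposition~\ref{green}, and integrate against $\mu$. On a graph this gives $l/12\le2\sigma/g+2I$. On a Riemann surface it gives
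$$
r_0+\frac12\int\log\frac{\rho}{\mu_+}\ \mu\le\frac{2\sigma}g+2I+\int\kappa(y,\iota y)\,\mu+O(1).
$$
Here $r_0=\frac\pi6l-\frac12\log l+O(1)$ is the constant term of $G_Y$ on the diagonal for the flat metric of area $1$.

By \eqref{mass} and Jensen's inequality, the integral on the left is at least $\log g-O(1)$. If $d(y,\iota y)$ is small, it is twice the distance from $y$ to one of the $2g-2$ fixed points of the isometry $\iota$. So the integral on the right is bounded, by \eqref{mass}. This proves \eqref{large}.

Let $e_k$ be an orthonormal basis of the odd part of $L^2(\mu_+)$ with $-dd^ce_k=\lambda_ke_k\mu_+$. Then $G^{\rm odd}=\sum e_k\otimes e_k/\lambda_k$ on the support of $\mu_+\otimes\mu_+$. Let $\alpha$ be an invariant form of norm $1$, so that $|\alpha|^2=\mu_+$, and let the $\alpha_i$ be an orthonormal basis of the odd forms. Since $m_+$ has no atoms, Lemma~\ref{measures} gives
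$$
a_k:=\int e_k\otimes e_k\ m_{+-}=2\sum_i\Big|\int e_k\,\alpha\overline\alpha_i\Big|^2 .
$$
By Bessel's inequality, $a_k\le2$ and $\sum a_k\le2g$. For $t>0$ put
$$
w_k=e^{-t\lambda_k}/\lambda_k,\qquad\Phi=\sum w_ke_k^2,\qquad S=\sum w_k=\int\Phi\,\mu_+ .
$$
As $1/\lambda_k\le w_k+t$, we have
\begin{equation}\label{heat}
\int G\,m_{+-}=\sum a_k/\lambda_k\le2S+2gt .
\end{equation}

The heat kernel of $\mu_+$ is non-negative at $(y,\iota y)$. So, on the support of $\mu_+$, the sum $\sum e^{-t\lambda_k}e_k^2$ is at most the corresponding sum over even eigenfunctions. These come from the characters of the circle or torus, so the latter sum is a constant
$$
\Pi\lesssim1+\sqrt{l/t}+\varepsilon/t .
$$
It follows that
$$
0\le\sum w_k|de_k|^2\le\tfrac12dd^c\Phi+\Pi\mu_+,
$$
and hence that $\|d\Phi\|^2\le2\Pi S$.

We now estimate $\sum w_kH(e_k)$ in two ways. By \eqref{transfer}, it is at least
$$
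2g\int\Phi\,\mu-4S\ge(2g-4)S-2g\sqrt{2\Pi SI}.
$$
By Lemma~\ref{schur}, it is
$$
\lesssim\|ds\|\,\|d\Phi\|+\Pi\int s\,\mu_+\lesssim\sqrt{\sigma\Pi S}+\Pi U .
$$
Thus $gS\lesssim\sqrt{gS\,\Pi U}+\Pi U$, and so $S\lesssim\Pi U/g$.

Given $\eta\ge1/g$, take $t=l/(\eta g)^2+\varepsilon/(\eta g)$, so that $\Pi\lesssim\eta g$. By \eqref{heat} and \eqref{large},
$$
\int G\,m_{+-}\lesssim\Big(\eta+\frac1{\eta^2g}+\frac1{\eta\log g}\Big)U .
$$
The choice $\eta=(\log g)^{-1/2}$ finishes the proof of Proposition~\ref{cross}. Theorems~\ref{double} and~\ref{main} follow.

\begin{remark}
For bielliptic curves, the order $1/g$ in Theorem~\ref{main} cannot be improved. Let $E$ be a complex elliptic curve. Take the double cover of $E\times\mathbb P^1$ branched along a general member of $|2L|$, where $L$ is sufficiently ample, and let $X$ be its generic fiber over $\mathbb P^1$. The relative canonical class has square $2L^2$. There are $4L^2$ singular fibers, each irreducible with one node. The formulas of \cite{Z1,Z2} give $\omega^2=\frac{2g+4}{3g}L^2$ and $\varphi=\frac{2g-2}{3g}L^2$. So
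$$
h(X)=\frac{9g}{(2g-2)(g+2)}\,\omega^2 .
$$
\end{remark}

\end{document}
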